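\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fk}{f_{\mathrm{KPZ}}}
\newcommand{\hfk}{\widehat f_{\mathrm{KPZ}}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[KPZ scaling without noise]{KPZ scaling without noise for a class of quantum spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

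\begin{document}

\begin{abstract}
We prove that the two-point function of a class of closed quantum spin chains, in a polarized eigenstate, converges to the KPZ scaling function of Pr\"ahofer and Spohn. The Hamiltonian is local and time independent, and no integrability is assumed. Convergence holds for individual chains with a static modulation of the exchange coupling, of arbitrarily small strength, and weakly in the coupling for translation invariant chains. The proof views the Hamiltonian as a lattice Burgers generator with imaginary viscosity.
\end{abstract}

\maketitle

\section{Model and results}

This paper derives the Kardar-Parisi-Zhang scaling function from a local dynamics that contains no noise. The generator of a lattice version of the stochastic Burgers equation has an anti-symmetric part, which carries the nonlinear current, and a symmetric part, which supplies viscosity and noise. The Sasamoto-Spohn model \cite{SS} is an example. Jara and Moreno Flores \cite{JM} proved its convergence to the Burgers equation under weak asymmetry, with dynamical estimates that rest on the symmetric part. Nonlinear fluctuating hydrodynamics \cite{Sp} predicts much more. At fixed asymmetry the two-point function should approach a universal function \cite{PS}, and it should do so even for Hamiltonian systems, which have no symmetric part.

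We consider spins $1/2$ and make the viscosity imaginary. The generator then becomes $-i$ times a quantum Hamiltonian. Each site $j\in\Z$ carries a copy of $\mathbb C^2$ with basis $|0\rangle,|1\rangle$ and spin operators $\vec s_j$. Let $\eta_j=s^z_j+\frac12$, let $T_j$ exchange the sites $j$ and $j+1$, and set
\[
Q_j=\tfrac12(1-T_j)=\tfrac14-\vec s_j\cdot\vec s_{j+1},\qquad
A_j=\tfrac12(\eta_j-\eta_{j+1})T_j=-i(\vec s_j\times\vec s_{j+1})^z .
\]
Fix $R\ge1$. Let $\cB$ be the space of operators $\beta$ on the sites $\{0,\dots,R\}$ which commute with $\eta_0+\dots+\eta_R$ and are such that $\beta$ and $\beta^*$ annihilate the symmetric tensors. We allow $\beta$ to be a bounded measurable function of a static environment $\omega$, whose law $\PP$ is stationary and ergodic under shifts. We write $\beta_j$ for the translate by $j$, in which $\omega$ is shifted too. The Hamiltonian is
\begin{equation}\label{eq:H}
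H=\sum_j\big(J_jQ_j+iA_j+b_j\big),
\end{equation}
where $J_j\in\R$ and $b\in\cB$ is Hermitian. The first two terms are the Heisenberg and Dzyaloshinskii-Moriya interactions. The third is an arbitrary interaction of the projector type of \cite{SM}, with no smallness assumption. It may contain Heisenberg couplings of any finite range, bounded exchange disorder and many-body terms.

Fix $\rho\in(0,1)$, and put $\chi=\rho(1-\rho)$, $v=2\rho-1$ and $\bar\eta_j=\eta_j-\rho$. On any ring, the polarized state $\Omega=\bigotimes_j(\sqrt{1-\rho}\,|0\rangle+\sqrt\rho\,|1\rangle)$ satisfies $H\Omega=0$. We study
\[
S(x,y;t)=\langle\Omega,e^{itH}\bar\eta_xe^{-itH}\bar\eta_y\Omega\rangle,\qquad
S(x,t)=\lim_{n\to\infty}\frac1{2n+1}\sum_{|y|\le n}S(y+x,y;t),
\]
where $S(x,y;t)$ is defined as a limit over large rings (Appendix \ref{sec:construction}). The Fourier transform of $S(\cdot,t)$ is the structure factor of the chain. We rescale it as
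\[
\Phi_t(\kappa)=\frac1\chi\sum_x\exp\Big(i\kappa\,\frac{x-vt}{2\chi^{1/3}t^{2/3}}\Big)S(x,t),
\]
and compare it with the characteristic function $\hfk$ of the Pr\"ahofer-Spohn density $\fk$ (Section \ref{sec:kpz}).

\begin{theorem}\label{thm:single}
Let $\Gamma>0$ and $J_j=\Gamma\xi_j$. Assume one of the following:
\begin{itemize}
\item[(a)] the $\xi_j$ are i.i.d.\ standard Cauchy variables, independent of $\omega$;
\item[(b)] $b$ is not random and $\xi_j=\tan\pi(\theta+j\alpha)$, with $\alpha$ irrational and all $\xi_j$ finite;
\item[(c)] $b$ is not random and $\xi_j=\sin\sqrt{|j|}$.
\end{itemize}
Then, almost surely in case {\rm(a)}, $S(x,t)$ exists, is summable in $x$, and
\[
\lim_{t\to\infty}\Phi_t(\kappa)=\hfk(\kappa)\qquad\text{for all }\kappa\in\R .
\]
\end{theorem}

The limit and the scaling constants do not depend on $b$ or $\Gamma$. We shall see that $|\Phi_t|\le1$, so the theorem also gives convergence to $\fk$ in $\mathcal S'(\R)$. In cases (b) and (c) there is no randomness at all. For translation invariant chains we prove the following.

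\begin{theorem}\label{thm:clean}
Let $b$ be non-random, and let $\Phi^J_t$ correspond to $J_j\equiv J$. For all $\kappa\in\R$ and $g\in L^1(\R)$,
\[
\lim_{t\to\infty}\int g(J)\,\Phi^J_t(\kappa)\,dJ=\hfk(\kappa)\int g(J)\,dJ .
\]
In particular, if $\Phi^J_t(\kappa)$ converges for all $J$ in a measurable set, then the limit is $\hfk(\kappa)$ for almost every $J$ in that set.
\end{theorem}

When $b=0$, rotating the spins about the $z$ axis turns \eqref{eq:H} into the XXZ chain with anisotropy $J/\sqrt{1+J^2}$, and turns $\Omega$ into its spin helix eigenstate \cite{PZK}. Exceptional couplings are to be expected: for $b=0$ and $J=0$ the chain is free and transport is ballistic.

Both results follow from a universality theorem for dissipative dynamics, which need not be Markov. For $\beta\in\cB$, let
\begin{equation}\label{eq:L}
L^\beta=\sum_j(A_j-Q_j+\beta_j),\qquad
S^\beta(x,t)=\E\langle\bar\eta_x\Omega,e^{tL^\beta}\bar\eta_0\Omega\rangle,
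\end{equation}
and define $\Phi^\beta_t$ from $S^\beta$ as above. Put $\bar Q=R^{-1}\sum_{x=0}^{R-1}Q_x$ and $\Re\beta=(\beta+\beta^*)/2$.

\begin{theorem}\label{thm:diss}
Assume that $\Re\beta\le(1-c)\bar Q$ for some $c>0$ and all $\omega$. Then $\Phi^\beta_t(\kappa)\to\hfk(\kappa)$ as $t\to\infty$, for all $\kappa\in\R$.
\end{theorem}

KPZ scaling of the two-point function was observed numerically in the Heisenberg chain at infinite temperature \cite{LZP}, although higher moments behave differently there \cite{Ro}. It was recently reported for chaotic quantum circuits \cite{SDKH}. Closest to our setting, the simulations of \cite{MCFM} suggest the exponent $3/2$ in a coherent superposition of quantum scars. We know of no earlier proof of convergence to $\fk$ for a time independent quantum Hamiltonian.

We do not prove convergence at a fixed $J$ in Theorem \ref{thm:clean}. Our results concern the two-point function in the state $\Omega$, and say nothing about thermal states. They also require bounded spins, so they do not cover the Sasamoto-Spohn model itself.

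The proofs combine several known ideas. The operator $L^0$ is the generator of the totally asymmetric simple exclusion process (TASEP), written as a spin chain as in \cite{GS}. Averaging a coupling against a Cauchy law moves it off the real axis, as in the one-particle models of Lloyd \cite{Ll} and of Grempel, Fishman and Prange \cite{GFP}. Comparison with TASEP through the Dirichlet form comes from Quastel and Valk\'o \cite{QV} and Quastel and Sarkar \cite{QS}. We also owe to \cite{QS} the idea that the cross term between a forward and a backward evolution is small. Our main step is to show that the whole resolvent expansion around TASEP vanishes term by term. Forward gradients live at valleys of the height function and backward gradients live at peaks. We separate the two by Harris' inequality, and show that the separation survives every step of the expansion.

Section \ref{sec:kpz} collects the results on TASEP that we use. Section \ref{sec:generator} sets up the resolvents, and Section \ref{sec:gradient} contains the gradient estimates. Theorem \ref{thm:diss} is proved in Section \ref{sec:diss}, and Theorems \ref{thm:single} and \ref{thm:clean} in Section \ref{sec:convergence}. Infinite volume limits are treated in the appendix.

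\vspace{2ex}

\noindent\textsc{Notations:} $\mu$ is the Bernoulli product measure of density $\rho$ on $\{0,1\}^\Z$. Functions may depend on $\eta$ and $\omega$, and $\tau_x$ shifts both, with $\tau_x\eta_0=\eta_x$. Without a subscript, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\mu\otimes\PP)$ when applied to functions. Inner products are antilinear in the first entry. Constants $C$ never depend on the wave number $k$ or on the scaling parameter $\eps$ introduced below.

\section{The KPZ scaling function}\label{sec:kpz}

The generator of TASEP is
\[
L=\sum_j\eta_j(1-\eta_{j+1})(T_j-1).
\]
Its adjoint $L^*$ in $L^2(\mu)$ generates TASEP with jumps to the left. We denote the two semigroups by $P_t$ and $P^*_t$. Let $S^{\rm T}(x,t)$ be the covariance of $\eta_x(t)$ and $\eta_0(0)$ for TASEP started from $\mu$. Then $\chi^{-1}S^{\rm T}(\cdot,t)$ is a probability distribution on $\Z$. The function $\fk$ is the even probability density $\frac14g_{\rm sc}''$ of \cite{PS,BFP}.

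\begin{theorem}[{\cite[Corollary 2]{BFP}, \cite{BS}}]\label{thm:tasep}
Under $\chi^{-1}S^{\rm T}(\cdot,t)$, the variable $(x+vt)/(2\chi^{1/3}t^{2/3})$ converges in law to $\fk$, and its second moment is bounded for $t\ge1$.
\end{theorem}

Let $\psi=-\bar\eta_0\bar\eta_1$ and $c(u)=\sum_x\langle\tau_x\psi,P_u\psi\rangle$. The Green-Kubo formula \cite{LQSY,QV} reads
\[
\sum_x(x+vt)^2S^{\rm T}(x,t)=\chi t+2\int_0^t(t-u)c(u)\,du .
\]
Taking Laplace transforms and using Theorem \ref{thm:tasep}, we get
\begin{equation}\label{eq:GK}
\int_0^\infty e^{-\lambda u}c(u)\,du\le C\lambda^{-1/3},\qquad 0<\lambda\le1 .
\end{equation}

We also need the environment seen from a second class particle. Its limit was constructed in \cite{FFK}.

\begin{theorem}[{\cite[Theorem 1.7 and Section 2]{MSZ}}]\label{thm:msz}
Start TASEP with one second class particle and i.i.d.\ Bernoulli$(\rho)$ occupations elsewhere. The configuration seen from this particle converges in law to a measure $\Psi$. Under $\Psi$, the numbers of particles in the first $x$ sites to its right, $x\ge1$, have the joint law of
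\[
Y_1(x)+\max_{0\le y\le x}\big(Y_2(y)-Y_1(y)\big),
\]
where $Y_1,Y_2$ are independent random walks from $0$ with Bernoulli$(\rho)$ steps.
\end{theorem}

\section{Generator and resolvents}\label{sec:generator}

We identify a function $f(\eta)$ with the vector $f\Omega$. On a ring, $\mu$ is constant on configurations with a given number of particles. An operator that conserves this number therefore has the same matrix in both descriptions. The symmetric tensors become the functions of the number of particles.

We have $\eta_j(1-\eta_{j+1})(T_j-1)=A_j-Q_j-\frac12(\eta_j-\eta_{j+1})$, and the last term telescopes. Thus \eqref{eq:L} becomes
\[
L^\beta=L+\sum_j\beta_j,\qquad S^0(x,t)=S^{\rm T}(-x,t).
\]

Let $\cC$ be the space of functions $f=\sum_{n\ge0}f_n$, where $f_n$ depends only on $\omega$ and $\eta_{-n},\dots,\eta_n$, and $\sum_ne^{an}\|f_n\|<\infty$ for every $a$. By Lemma \ref{lem:series} in the appendix, $P^\beta_t=e^{tL^\beta}$ is defined on $\cC$ by its power series and preserves $\cC$.

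For $k\in\R$ and $f,g\in\cC$, set
\[
\langle f,g\rangle_k=\sum_xe^{ikx}\,\E\operatorname{Cov}_\mu(\tau_xf,g).
\]
This form is nonnegative. Let $\cH_k$ be the Hilbert space obtained by removing null vectors and completing. The function $e=\chi^{-1/2}\bar\eta_0$ is a unit vector, and
\begin{equation}\label{eq:Shat}
\chi^{-1}\sum_xe^{ikx}S^\beta(x,t)=\langle e,P^\beta_te\rangle_k .
\end{equation}

Write $g^{(k)}=\sum_xe^{-ikx}\tau_xg$. This sum is formal, but its increments under local changes of $\eta$ are well defined. We define the gradient $D:\cH_k\to L^2(\mu\otimes\PP)$ on $\cC$ by
\[
Dg=Q_0g^{(k)},\qquad\text{so that}\qquad Q_yg^{(k)}=e^{-iky}\tau_yDg .
\]
Since $D^*a=Q_0a$ for $a\in\cC$, the operator $D$ is closable, and we pass to its closure. Translation invariance gives $\langle f,\sum_j\beta_jg\rangle_k=\langle f^{(k)},\beta g^{(k)}\rangle$ for $\beta\in\cB$. In particular $-\Re\langle f,Lf\rangle_k=\|Df\|^2$, and
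\begin{equation}\label{eq:coercive}
-\Re\langle f,L^\beta f\rangle_k\ge c\|Df\|^2\qquad\text{if }\Re\beta\le(1-c)\bar Q,\quad c\ge0 .
\end{equation}
In that case $P^\beta_t$ extends to a contraction semigroup on $\cH_k$, with $\cC$ as a core. Hence $|\Phi^\beta_t|\le1$.

The kernel of $q=R\bar Q$ consists of the symmetric tensors, so any $\beta\in\cB$ can be written as $q\beta'q$ with $\|\beta'\|\le C\|\beta\|$. It follows that, on $\cC$,
\begin{equation}\label{eq:K}
L^\beta=L+D^*KD,\qquad K=\sum_{x,y=0}^{R-1}e^{ik(x-y)}\tau_{-x}\beta'\tau_y,\qquad \|K\|\le C\sup_\omega\|\beta\| .
\end{equation}

\begin{definition}
We call $\beta$ \emph{Markov} if $\beta=\sum_\pi r_\pi(\omega)(\pi-1)$ with bounded $r_\pi\ge0$. Here $\pi$ runs over the permutations of $\{0,1\}^{R+1}$ that preserve the number of particles, acting by $f\mapsto f\circ\pi$.
\end{definition}

For such $\beta$ and each $\omega$, the operator $L^\beta$ generates a Markov process with invariant measure $\mu$. Moreover, \eqref{eq:coercive} holds with $c=1$. For $\Re z>0$, let $G^\beta_z=(z-L^\beta)^{-1}$ and $G_z=G^0_z$. Every $u=G^\beta_zf$ satisfies
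\begin{equation}\label{eq:energy}
\Re z\,\|u\|_k^2+\|Du\|^2\le\Re\langle u,f\rangle_k .
\end{equation}
Taking $f=D^*a$, we see that $G^\beta_zD^*$ extends to all of $L^2(\mu\otimes\PP)$, with
\begin{equation}\label{eq:res}
\|G^\beta_zD^*\|\le(\Re z)^{-1/2},\qquad\|DG^\beta_zD^*\|\le1 .
\end{equation}
The same bounds hold for the adjoint resolvent. Since $\cC$ is a core, \eqref{eq:K} gives
\begin{equation}\label{eq:resid}
G^\beta_z-G_z=G_zD^*KDG^\beta_z=G^\beta_zD^*KDG_z .
\end{equation}

\section{Gradient estimates}\label{sec:gradient}

We measure heights from the bond $(0,1)$. Set $h_\eta(0)=h_\eta(1)=0$ and
\[
h_\eta(x)=\sum_{y=2}^x(1-2\eta_y)\quad(x\ge2),\qquad
h_\eta(x)=\sum_{y=x}^{-1}(2\eta_y-1)\quad(x\le-1).
\]
A function of $\eta$ is called \emph{increasing} if $h_\eta\le h_{\eta'}$ implies $f(\eta)\le f(\eta')$. Decreasing functions and sets are defined in the same way. They do not depend on $\eta_0,\eta_1$. An increasing function is largest when the origin lies in a valley.

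\begin{lemma}\label{lem:bochner}
There are continuous increasing functions $w_t(\eta)\ge0$ such that, for $g$ in the domain of $D$ and $\delta>0$,
\begin{equation}\label{eq:bochner}
\|DP_tg\|\le e^{t/2}\|Dg\|,\qquad
\|\one_{\{w_t<\delta\}}DP_tg\|\le\sqrt\delta\,\|Dg\| .
\end{equation}
The same bounds hold for $P^*_t$, with the decreasing functions $w^*_t(\eta)=w_t(1-\eta)$. Moreover, for $0<\lambda\le1$,
\begin{equation}\label{eq:W}
|DP_te|\le C|k|\,w_t,\qquad
\Big\|\int_0^\infty e^{-\lambda t}w_t\,dt\Big\|\le C\lambda^{-7/6}.
\end{equation}
Finally, $w^*_t$ is the density with respect to $\mu$ of the law at time $t$ in Theorem \ref{thm:msz}, when the sites $0,1$ are merged into the site of the second class particle.
\end{lemma}

\begin{proof}
Let $\zeta$ be the restriction of $\eta$ to $\Z\setminus\{0,1\}$, and let $(\zeta;10)$ and $(\zeta;01)$ be its two completions with one particle. Then $Dg=\frac12(\eta_1-\eta_0)\partial g$, where
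\[
\partial g(\zeta)=g^{(k)}(\zeta;01)-g^{(k)}(\zeta;10).
\]
From $(\zeta;10)$, a jump across $(0,1)$ is possible. From $(\zeta;01)$, a jump across $(1,2)$ is possible if $\zeta_2=0$, and a jump across $(-1,0)$ is possible if $\zeta_{-1}=1$. All other jumps are common to both. Hence $\partial Lg=\cL_k\partial g$, where
\[
\cL_ka=\sum_{|y|\ge2}\zeta_y(1-\zeta_{y+1})(T_y-1)a-a
+e^{-ik}(1-\zeta_2)\,a\circ\sigma_++e^{ik}\zeta_{-1}\,a\circ\sigma_- .
\]
Here $\sigma_\pm$ recenters $(\zeta;01)$ and $\omega$ at the neighboring bond. Thus $\sigma_+$ carries a hole from the right of the origin to its left, and $\sigma_-$ carries a particle from the left to the right.

We compute the transpose of $\cL_0$. The sum over $y$ gives the jumps to the left, plus the telescopic potential $\zeta_{-1}-\zeta_2$. The map $\sigma_+$ is a measure preserving bijection from $\{\zeta_2=0\}$ to $\{\zeta_{-1}=0\}$. Likewise, $\sigma_-$ is one from $\{\zeta_{-1}=1\}$ to $\{\zeta_2=1\}$. The transpose is therefore
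\[
a\mapsto\sum_{|y|\ge2}(1-\zeta_y)\zeta_{y+1}(T_y-1)a
+(1-\zeta_{-1})(a\circ\sigma_+^{-1}-a)+\zeta_2(a\circ\sigma_-^{-1}-a).
\]
This generates the leftward TASEP seen from a second class particle. (The identification of such a particle with a pair of sites is that of \cite{FP}.) For $k\ne0$, the jumps of this particle carry the phases $e^{\mp ik}$.

By Lemma \ref{lem:series}, the identity $\partial L=\cL_k\partial$ exponentiates to $\partial P_t=\Pi^k_t\partial$, with $\Pi^k_t=e^{t\cL_k}$. The operator $\Pi^0_t$ maps the initial density of a Markov process to its density at time $t$. So it is positive and preserves integrals, and $|\Pi^k_ta|\le\Pi^0_t|a|$ by the Feynman-Kac formula. Let $w_t=\Pi^0_t1$. The Cauchy-Schwarz inequality gives
\[
|\partial P_tg|^2\le w_t\,\Pi^0_t|\partial g|^2 .
\]
Since $\cL_01=\zeta_{-1}-\zeta_2\le1$, we have $w_t\le e^t$. Integration now yields \eqref{eq:bochner}. Exchanging particles and holes gives the statements on $P^*_t$ and $w^*_t$.

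The function $\partial e=\chi^{-1/2}(e^{-ik}-1)$ is constant, which gives the first bound in \eqref{eq:W}. For $k=0$ we have $\cL_01=\partial\psi$, and so
\[
\int_0^\infty e^{-\lambda t}w_t\,dt=\lambda^{-1}(1+\partial G_\lambda\psi).
\]
By \eqref{eq:energy} and \eqref{eq:GK}, $\|DG_\lambda\psi\|^2\le C\lambda^{-1/3}$. This gives the second bound.

It remains to show that $w_t$ is continuous and increasing. Run TASEP from $\eta=(\zeta;10)$ and from $\eta'=(\zeta;01)$ with the same clocks. Divide $\partial P_te=\Pi^k_t\partial e$ by $k$ and let $k\to0$. We obtain
\[
w_t(\zeta)=E\sum_xx\,\big(\eta'_x(t)-\eta_x(t)\big)=\tfrac12E\sum_x\big(Z'_t(x)-Z_t(x)\big).
\]
Here $Z,Z'$ are the usual height functions, with increments $1-2\eta_x$ and $1-2\eta'_x$, normalized by $Z_0(0)=0$ and $Z'_0(0)=2$. Continuity follows from the finite speed of propagation.

A ring of the clock at $x$ replaces $Z(x)$ by $\min(Z(x-1),Z(x+1))+1$. The evolution thus preserves order and commutes with minima. We have $Z_0=\min(Z'_0,V_0)$ for $V_0(x)=|x|$. Hence $Z'_t-Z_t=(Z'_t-V_t)^+$, where the evolution $V_t$ of $V_0$ does not depend on $\zeta$. This is an increasing function of $Z'_0$, and hence of $h_\eta$.
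\end{proof}

\begin{lemma}\label{lem:singular}
For every $\delta>0$, $\mu(w^*_t\ge\delta)\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Let $N(x)$ count the particles in the first $x$ sites to the right of the second class particle, and let
\[
\Lambda_n=\frac1n\sum_{i=1}^n2^{-i/2}\big(N(2^i)-\rho2^i\big).
\]
Under $\mu$, $\Lambda_n$ is centered with variance $O(1/n)$. Under $\Psi$, we have $N\ge Y_1+W^+$ with $W=Y_2-Y_1$. The means of $2^{-i/2}W(2^i)^+$ converge to $c_0=\sqrt{\chi/\pi}$. For $i<j$, $W(2^j)^+$ differs by at most $|W(2^i)|$ from a variable independent of $W(2^i)$. The covariances of the normalized variables are therefore $O(2^{-|i-j|/2})$.

Consequently the cylinder sets $E_n=\{\Lambda_n>c_0/2\}$ satisfy $\mu(E_n)\to0$ and $\Psi(E_n)\to1$. By Theorem \ref{thm:msz} and Markov's inequality,
\[
\limsup_{t\to\infty}\mu(w^*_t\ge\delta)\le\mu(E_n)+\delta^{-1}\Psi(E_n^c).
\]
Let $n\to\infty$.
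\end{proof}

For a closed decreasing set $U$ and $N>0$, define the closed decreasing set
\[
U^N=\big\{\eta:\ \text{for some }\zeta\in U,\ h_\eta(x)\le h_\zeta(x)+N(1+|x|)^{1/3}\text{ for all }x\big\}.
\]

\begin{lemma}\label{lem:enlarge}
If $\mu(U_n)\to0$, then $\mu(U_n^N)\to0$ for every $N$.
\end{lemma}

\begin{proof}
Sample $\eta$ from $\mu$. Mark each site $y\notin\{0,1\}$ independently with probability $\min(1,m|y|^{-2/3})$. Obtain $\eta'$ by filling the marked sites on the right and emptying those on the left. As $\sum|y|^{-4/3}<\infty$, Kakutani's theorem shows that the law $\mu'$ of $\eta'$ is absolutely continuous with respect to $\mu$.

For $|x|\le m^{3/2}$, $h_{\eta'}(x)$ takes its lowest possible value. For larger $|x|$, $(h_\eta(x)-h_{\eta'}(x))/2$ is a sum of independent Bernoulli variables, and its mean is at least $m|x|^{1/3}/C$. By Chernoff's bound, with probability $1-o_m(1)$, we have $h_\eta(x)-h_{\eta'}(x)\ge N(1+|x|)^{1/3}$ for all these $x$. On this event, $\eta\in U_n^N$ implies $\eta'\in U_n$. Hence $\mu(U_n^N)\le\mu'(U_n)+o_m(1)$. Let $n\to\infty$ and then $m\to\infty$.
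\end{proof}

\begin{lemma}\label{lem:local}
Let $\beta$ be Markov and $t_0<\infty$. There exist $C$ and $\delta_N\to0$ such that, for $t\le t_0$, all large $N$ and every closed decreasing set $U$,
\[
\|\one_UKa\|\le C\|\one_{U^N}a\|,\qquad
\|\one_UDP^\beta_tg\|\le C\|\one_{U^N}Dg\|+\delta_N\|Dg\| .
\]
\end{lemma}

\begin{proof}
For $r\ge1$, let
\[
M_ra(\eta)=\max\big\{|\tau_ya(\zeta)|:\ |y|\le r,\ \zeta=\eta\text{ outside }[-r,r]\big\}.
\]
Then $\|M_ra\|\le C^r\|a\|$. The shifts and modifications involved change $h$ by at most $Cr$, uniformly in space. Hence
\begin{equation}\label{eq:Mr}
\|\one_UM_ra\|\le C^r\|\one_{U^N}a\|\qquad\text{if }N\ge Cr .
\end{equation}
By \eqref{eq:K}, $|Ka|\le CM_Ra$, which proves the first bound.

For the second, we may assume by density that $g$ depends on finitely many sites. Construct the process from Poisson clocks of a fixed rate attached to the windows $\{j,\dots,j+R\}$. Each ring applies a random map that conserves the number of particles in its window. Start two copies from configurations that differ by an exchange at $(0,1)$.

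Up to time $t_0$, the copies agree outside an interval $[-r_*,r_*]$ determined by the clocks. The probabilities $p_r=P(r_*=r)$ decay faster than any exponential, because reaching distance $r$ requires an ordered chain of at least $r/R-1$ rings. The copies have equally many particles in the interval, so they are joined by at most $(2r_*+1)^2$ nearest neighbor exchanges inside it. An exchange at $(y,y+1)$ changes $g^{(k)}$ by $2|\tau_yDg|$ in absolute value. By the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:pointwise}
|DP^\beta_tg|\le\sum_r(2r+1)^2p_r^{1/2}\big(P^\beta_t(M_rDg)^2\big)^{1/2}.
\end{equation}

Next, for the stationary process, $\|\one_U(P^\beta_t|a|^2)^{1/2}\|^2=E[\one_U(\eta(0))\,|a(\eta(t))|^2]$. Condition on $\eta(t)$ and reverse time. The reversed process has a construction of the same kind. In it, the change of $h(x)$ is bounded by a constant times the number of rings near $x$ or near $0$. The probability that this change exceeds $\frac N2(1+|x|)^{1/3}$ for some $x$ is $o_N(1)$, uniformly in the starting point, in $\omega$ and in $t\le t_0$. Therefore
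\[
\|\one_U(P^\beta_t|a|^2)^{1/2}\|\le\|\one_{U^{N/2}}a\|+o_N(1)\|a\| .
\]
Insert this in \eqref{eq:pointwise}. For $r\le N/(2C)$, use \eqref{eq:Mr} and $(U^{N/2})^{N/2}\subset U^N$. The remaining terms contribute $o_N(1)\|Dg\|$.
\end{proof}

\section{Universality of the dissipative dynamics}\label{sec:diss}

Until Section \ref{sec:general}, we assume that $\beta$ is Markov and so small that $\|K\|\le1/2$ for all $k$. Fix $\kappa\in\R$ and $s>0$. For $\eps\to0$, let
\[
k=\frac{\kappa\,\eps^{2/3}}{2\chi^{1/3}},\qquad z=\eps s+ikv .
\]

\begin{proposition}\label{prop:res}
We have $\eps\langle e,(G^\beta_z-G_z)e\rangle_k\to0$ as $\eps\to0$.
\end{proposition}

To prove it, set $F=\sqrt\eps\,G_ze$ and $F^*=\sqrt\eps\,G_z^*e$. By \eqref{eq:energy},
\[
\|F\|_k\le\eps^{-1/2}s^{-1},\qquad\|DF\|\le s^{-1/2},\qquad\|DF^*\|\le s^{-1/2}.
\]
The operators $X_z=DG_zD^*$ are contractions by \eqref{eq:res}. Iterating \eqref{eq:resid}, we get
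\begin{equation}\label{eq:expansion}
\eps\langle e,(G^\beta_z-G_z)e\rangle_k=\sum_{m\ge0}\langle DF^*,Ka_m\rangle,\qquad a_m=(X_zK)^mDF .
\end{equation}
The $m$-th term is at most $2^{-m}/s$ in modulus, so it suffices to show that each term tends to zero.

For a family $a$ in $L^2(\mu\otimes\PP)$ indexed by $\eps$, write $\tn a=\limsup_{\eps\to0}\|a\|$.

\begin{definition}
A family $a$ belongs to $\cM$ if $\tn a<\infty$ and $\tn{\one_{U_n}a}\to0$ for every sequence of closed decreasing sets $U_n$ with $\mu(U_n)\to0$.
\end{definition}

The class $\cM$ is a vector space, closed for the seminorm $\tn\cdot$. By Lemmas \ref{lem:enlarge} and \ref{lem:local}, it is stable under $K$.

\subsection{The first term}

\begin{lemma}\label{lem:first}
We have $DF\in\cM$.
\end{lemma}

\begin{proof}
By \eqref{eq:W}, $|DF|\le W$, where $W=C\eps^{7/6}\int_0^\infty e^{-\eps st}w_t\,dt$ and $\|W\|\le C$. The function $W^2$ is increasing in each of the independent variables $(1-\eta_y)_{y\ge2}$ and $(\eta_y)_{y\le-1}$. The indicator of a decreasing set $U$ is decreasing in them. Harris' inequality gives $\|\one_UW\|^2\le\mu(U)\|W\|^2$.
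\end{proof}

\subsection{Long times}

\begin{lemma}\label{lem:long}
If $a\in\cM$, then
\[
\lim_{\eps\to0}\langle DF^*,a\rangle=0,\qquad\lim_{\lambda\downarrow0}\tn{(X_z-X_\lambda)a}=0 .
\]
\end{lemma}

\begin{proof}
Fix $\delta>0$. By Lemma \ref{lem:singular}, we can fix $t$ so that the closed decreasing set $U=\{w^*_t\ge\delta\}$ satisfies $\tn{\one_Ua}\le\delta$. Suppose that $g=cP^*_tg+g'$ with $|c|\le1$. Splitting over $U$ and its complement, and using \eqref{eq:bochner} on the latter, we find
\begin{equation}\label{eq:split}
|\langle Dg,a\rangle|\le\|Dg\|\big(\|\one_Ua\|+\sqrt\delta\,\|a\|\big)+\|Dg'\|\,\|a\| .
\end{equation}
For $g=F^*$, take $c=e^{-\bar zt}$ and $g'=\sqrt\eps\int_0^te^{-\bar zu}P^*_ue\,du$. Then $\|Dg'\|\to0$. Since $\delta$ is arbitrary, the first claim follows.

For the second, let $\|a'\|=1$. Then $\langle a',(X_z-X_\lambda)a\rangle=\langle Dg,a\rangle$, where
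\[
g=(G_z^*-G_\lambda^*)D^*a'=(\lambda-\bar z)G_\lambda^*g_0,\qquad g_0=G_z^*D^*a' .
\]
By \eqref{eq:res}, $\|Dg\|\le2$ and $\|Dg_0\|\le1$. Take $c=e^{-\lambda t}$ and $g'=(\lambda-\bar z)\int_0^te^{-\lambda u}P^*_ug_0\,du$. By \eqref{eq:bochner}, $\|Dg'\|\le|\lambda-\bar z|\,te^{t/2}$. The supremum of \eqref{eq:split} over $a'$ gives
\[
\tn{(X_z-X_\lambda)a}\le2\delta+\big(2\sqrt\delta+\lambda te^{t/2}\big)\tn a .
\]
Let $\lambda\to0$ and then $\delta\to0$.
\end{proof}

\subsection{Bounded times}

\begin{lemma}\label{lem:short}
For fixed $\lambda>0$ and $m\ge0$, the family $a^\lambda_m=(X_\lambda K)^mDF$ belongs to $\cM$.
\end{lemma}

\begin{proof}
Fix $\theta\in(0,1]$, so that $\theta\beta$ is Markov, and let $Y=G^{\theta\beta}_\lambda F$. Apply the last form of \eqref{eq:resid}, with $\lambda$ and $\theta\beta$, to the vector $(\lambda-L)F=(\lambda-z)F+\sqrt\eps\,e$. This gives
\begin{equation}\label{eq:Y}
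\lambda Y=F+\theta\,G^{\theta\beta}_\lambda D^*KDF+G^{\theta\beta}_\lambda(zF-\sqrt\eps\,e).
\end{equation}
Since $|z|=O(\eps^{2/3})$, we have $\|zF-\sqrt\eps\,e\|_k=O(\eps^{1/6})$. Applying $D$ and iterating \eqref{eq:resid}, we obtain
\begin{equation}\label{eq:theta}
\lambda DY=\sum_{m\ge0}\theta^ma^\lambda_m+o(1)\qquad\text{in }L^2(\mu\otimes\PP).
\end{equation}

We claim that $DY\in\cM$. For every $t_0$,
\[
DY=\int_0^{t_0}e^{-\lambda t}DP^{\theta\beta}_tF\,dt+e^{-\lambda t_0}DP^{\theta\beta}_{t_0}Y .
\]
The integral belongs to $\cM$ by Lemmas \ref{lem:enlarge}, \ref{lem:local} and \ref{lem:first}. By \eqref{eq:Y} and \eqref{eq:res}, the vector $L^{\theta\beta}Y=\lambda Y-F$ has norm at most $C_\lambda$ in $\cH_k$, uniformly in $\eps$. Hence $u=P^{\theta\beta}_{t_0}Y-Y$ satisfies $\|u\|_k\le C_\lambda t_0$ and $\|L^{\theta\beta}u\|_k\le2C_\lambda$. By \eqref{eq:coercive}, $\|Du\|^2\le2C_\lambda^2t_0$. The last term above is therefore at most $e^{-\lambda t_0}(\|DY\|+C_\lambda\sqrt{2t_0})$ in norm. Letting $t_0\to\infty$ proves the claim.

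Thus the series in \eqref{eq:theta} belongs to $\cM$ for every $\theta\in(0,1]$, and $\|a^\lambda_m\|\le2^{-m}s^{-1/2}$. Suppose that the coefficients of order less than $m$ belong to $\cM$. Subtract them, divide by $\theta^m$ and let $\theta\to0$. Since $\cM$ is closed, $a^\lambda_m\in\cM$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:res}]
We show by induction that $a_m\in\cM$ and that $\tn{a_m-a^\lambda_m}\to0$ as $\lambda\to0$. For $m=0$ this is Lemma \ref{lem:first}. For the inductive step, write
\[
a_{m+1}-a^\lambda_{m+1}=(X_z-X_\lambda)Ka_m+X_\lambda K(a_m-a^\lambda_m).
\]
The first term tends to zero by Lemma \ref{lem:long}, since $Ka_m\in\cM$. The second does so by the induction hypothesis. Lemma \ref{lem:short} and the closedness of $\cM$ then give $a_{m+1}\in\cM$. By the first part of Lemma \ref{lem:long}, every term of \eqref{eq:expansion} tends to zero.
\end{proof}

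\subsection{Convergence at fixed times}

Consider the contraction semigroup $V_t=e^{-ikvt/\eps}P^\beta_{t/\eps}$, and let $u_\eps(t)=\langle e,V_te\rangle_k$. By \eqref{eq:Shat},
\[
u_\eps(t)=\Phi^\beta_{t/\eps}(\kappa t^{2/3}),\qquad
\int_0^\infty e^{-st}u_\eps(t)\,dt=\eps\langle e,G^\beta_ze\rangle_k .
\]
By Theorem \ref{thm:tasep} and Proposition \ref{prop:res}, this Laplace transform converges, for every $s>0$, to that of $u(t)=\hfk(\kappa t^{2/3})$.

Let $e_s=s\int_0^\infty e^{-st}V_te\,dt$. The function $t\mapsto\langle e,V_te_s\rangle_k$ is $2s$-Lipschitz, and it differs from $u_\eps$ by at most $\|e_s-e\|_k$. Moreover,
\[
\limsup_{\eps\to0}\|e_s-e\|_k^2\le2-2\int_0^\infty se^{-st}u(t)\,dt,
\]
which tends to zero as $s\to\infty$. So $u_\eps$ is asymptotically equicontinuous, and it converges to $u$ locally uniformly. At $t=1$, this proves Theorem \ref{thm:diss} for small Markov $\beta$.

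\subsection{General perturbations}\label{sec:general}

On each sector with a fixed number of particles, the elements of $\cB$ are the matrices whose rows and columns sum to zero. By Birkhoff's theorem on doubly stochastic matrices, the operators $\pi-1$ span $\cB$. Any $\beta$ can thus be written as $\beta^1-\beta^2+i\beta^3-i\beta^4$ with Markov $\beta^m$.

For $\theta\in\mathbb C^4$, let $\beta(\theta)=\sum_m\theta_m\beta^m$. Let $\Theta$ be the set of $\theta$ for which $\beta(\theta)$ satisfies the hypothesis of Theorem \ref{thm:diss}. This set is convex, and it contains $0$ and $(1,-1,i,-i)$. It is open, because $\Re\beta\le C\|\beta\|\bar Q$ on $\cB$.

By Lemma \ref{lem:series} and \eqref{eq:coercive}, the functions $\theta\mapsto\Phi^{\beta(\theta)}_t(\kappa)$ are holomorphic and bounded by $1$ on $\Theta$. We have shown that they converge to $\hfk(\kappa)$ on a real cube $[0,\delta]^4$. A holomorphic function on $\Theta$ which is constant on this cube is constant. By Montel's theorem, the convergence holds throughout $\Theta$. This proves Theorem \ref{thm:diss}.\qed

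\section{Convergence of the unitary dynamics}\label{sec:convergence}

For $\nu\in\mathbb C$, let $\beta_\nu=(1-\nu)\bar Q-ib$. Then
\begin{equation}\label{eq:nu}
L^{\beta_\nu}=\sum_j(A_j-\nu Q_j-ib_j),
\end{equation}
which is $-iH$ with $J_j\equiv-i\nu$. Theorem \ref{thm:diss} applies whenever the viscosity $\nu$ has positive real part.

\subsection{Translation invariant chains}

The function $\nu\mapsto\Phi^{\beta_\nu}_t(\kappa)$ is entire. It is bounded by $1$ on $\{\Re\nu\ge0\}$, and it equals $\Phi^J_t(\kappa)$ at $\nu=iJ$. By Poisson's formula, for $\Gamma>0$ and $J_0\in\R$,
\[
\int\frac{\Gamma\,\Phi^J_t(\kappa)}{\pi(\Gamma^2+(J-J_0)^2)}\,dJ=\Phi^{\beta_{\Gamma+iJ_0}}_t(\kappa)\longrightarrow\hfk(\kappa).
\]
Poisson kernels span a dense subspace of $L^1(\R)$, and $|\Phi^J_t|\le1$. This proves the convergence in Theorem \ref{thm:clean}. The last assertion follows by dominated convergence.\qed

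\subsection{Cauchy couplings}

On the ring $\{-n,\dots,n\}$, the correlation is
\[
S_n(x,0;t)=\langle\bar\eta_x\Omega,e^{-itH}\bar\eta_0\Omega\rangle .
\]
The right side is an entire function of the variables $\xi_j$. It is bounded by $\chi$ when all $\Im\xi_j\le0$, since $-iH$ is then dissipative. Averaging over a standard Cauchy variable therefore amounts to evaluating it at $-i$. Doing so for each $\xi_j$ replaces $-iH$ by \eqref{eq:nu} with $\nu=\Gamma$. Letting $n\to\infty$ with Lemmas \ref{lem:series} and \ref{lem:LR}, we find that $S(x,0;t)$ has mean $S^{\beta_\Gamma}(x,t)$ over $(\xi,\omega)$.

The pair $(\xi,\omega)$ is ergodic. Hence, almost surely,
\begin{equation}\label{eq:exact}
S(x,t)=S^{\beta_\Gamma}(x,t)
\end{equation}
for all $x$ and all rational $t\ge0$. To pass to real $t$, note that
\[
|S(x,y;t)-S(x,y;t')|\le\min\big\{2,\ C(1+|J_{x-1}|+|J_x|)\,|t-t'|\big\}.
\]
By the ergodic theorem, the spatial average of the right side tends to zero with $|t-t'|$. Theorem \ref{thm:diss} now gives case (a) of Theorem \ref{thm:single}.

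\subsection{Quasi-periodic couplings}

If $\Im\theta<0$, every $\tan\pi(\theta+j\alpha)$ lies in the lower half plane, and it tends to $-i$ as $\Im\theta\to-\infty$. So $S_n(x,0;t)$ extends to a bounded, holomorphic, $1$-periodic function of $\theta$ in the lower half plane. It is continuous up to the real line, except at finitely many points per period. Its mean over $\theta\in[0,1]$ is its limit at $-i\infty$, which is again the ring correlation for \eqref{eq:nu} with $\nu=\Gamma$.

The bonds with $|\xi_j|\le1$ have bounded gaps, uniformly in $\theta$. By Lemma \ref{lem:LR}, $S_n(x,0;t)\to S(x,0;t)$ uniformly over admissible $\theta$. Each $S_n$ is Riemann integrable in $\theta$, and a shift by $y$ sites changes $\theta$ into $\theta+y\alpha$. Weyl's equidistribution theorem gives \eqref{eq:exact} for every admissible $\theta$, and case (b) follows. For $b=0$ and $\Gamma=1$, the two-point function of this deterministic chain is exactly $S^{\rm T}(-x,t)$.

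\subsection{Slowly varying couplings}

In case (c), $J_{y+j}-J_y\to0$ as $|y|\to\infty$, for each fixed $j$. Let $S^J$ be the two-point function for the constant coupling $J$. By Lemma \ref{lem:LR} and continuity in finite volume,
\[
S(y+x,y;t)-S^{J_y}(x,t)\longrightarrow0\qquad\text{as }|y|\to\infty .
\]
The sequence $\sqrt{|y|}$ is equidistributed modulo $2\pi$. Hence $S(x,t)=\int g(J)S^J(x,t)\,dJ$, where $g$ is the arcsine density on $[-\Gamma,\Gamma]$. By Lemma \ref{lem:series}, $S^J(x,t)$ is summable in $x$ uniformly on this interval. Theorem \ref{thm:clean} gives case (c), and completes the proof of Theorem \ref{thm:single}.\qed

\appendix

\section{Construction of the dynamics}\label{sec:construction}

The first lemma is a version of Araki's estimate for one-dimensional systems \cite{Ar}.

\begin{lemma}\label{lem:series}
For $f\in\cC$, the series $\sum_mt^m(L^\beta)^mf/m!$ converges to an element of $\cC$. The convergence holds in $L^2(\mu\otimes\PP)$ and in $\cH_k$, uniformly for bounded $t$ and $\beta$. The same is true for $L^*$, for $\cL_k$ and for its transpose. The two-point functions of $L^\beta$ on large rings converge to those defined by this series.
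\end{lemma}

\begin{proof}
Each summand $\eta_j(1-\eta_{j+1})(T_j-1)+\beta_j$ annihilates functions that do not depend on its sites. Let $f$ depend on the sites in $[-n,n]$, and write $L^\beta f=L'f+L''f$, where $L'$ collects the terms supported in this interval. Then $\|L'f\|\le C(n+1)\|f\|$ and $\|L''f\|\le C\|f\|$, and $L''f$ depends on the sites in $[-n-R,n+R]$.

Iterate this splitting, enlarging the interval at each use of $L''$. The terms with exactly $i$ factors $L''$ depend on the sites in $[-n-iR,n+iR]$. The sum of their norms is at most
\[
\sum_{m\ge i}\frac{|t|^m}{m!}\binom miC^m(n+iR+1)^{m-i}\|f\|
=\frac{(C|t|)^i}{i!}\,e^{C|t|(n+iR+1)}\|f\| .
\]
This decays faster than any exponential in $i$, and grows at most exponentially in $n$. Also $\|f\|_k\le\sqrt{4n+1}\,\|f\|$. The first claims follow. For $\cL_k$ and its transpose, include the two shift terms in $L''$. On a ring the same bounds hold, and the terms whose intervals do not wrap around are unchanged.
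\end{proof}

In the Markov cases, these series coincide with the semigroups given by the graphical construction, both being limits of finite volume dynamics.

The couplings in cases (a) and (b) of Theorem \ref{thm:single} are unbounded. Call the bond $(j,j+1)$ \emph{weak} if $|J_j|\le\Gamma$. In all three cases there are infinitely many weak bonds in both directions, almost surely in case (a).

\begin{lemma}\label{lem:LR}
Consider a ring that contains at least $d$ weak bonds on each side of $x$. Then $e^{itH}\eta_xe^{-itH}$ is within $C_te^{-d}$, in operator norm, of the evolution of $\eta_x$ under the terms of $H$ that lie between the $d$-th weak bonds on either side. The constant depends only on $t$, $R$, $\Gamma$ and $\sup\|b\|$. In particular, the limit $S(x,y;t)$ exists and is covariant under translations.
\end{lemma}

\begin{proof}
Cut the chain at the weak bonds, and regard each block as a single site. The terms of $H$ contained in one block become on-site terms. The other terms are uniformly bounded. Each of them meets at most $R+1$ consecutive blocks, and each block meets a bounded number of them. The Lieb-Robinson bound holds with constants that do not depend on the on-site terms \cite[Section 3]{NSY}. Apply it to the bounded terms that cross the two outer weak bonds, and conclude by Duhamel's formula.
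\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar} H. Araki, Gibbs states of a one dimensional quantum lattice, \emph{Comm. Math. Phys.} 14 (1969).

\bibitem{BFP} J. Baik, P. L. Ferrari and S. P\'ech\'e, Convergence of the two-point function of the stationary TASEP, in \emph{Singular Phenomena and Scaling in Mathematical Models}, Springer (2014); arXiv:1209.0116.

\bibitem{BS} M. Bal\'azs and T. Sepp\"al\"ainen, Order of current variance and diffusivity in the asymmetric simple exclusion process, \emph{Ann. of Math.} 171 (2010).

\bibitem{FFK} P. A. Ferrari, L. R. G. Fontes and Y. Kohayakawa, Invariant measures for a two-species asymmetric process, \emph{J. Stat. Phys.} 76 (1994).

\bibitem{FP} P. A. Ferrari and L. P. R. Pimentel, Competition interfaces and second class particles, \emph{Ann. Probab.} 33 (2005).

\bibitem{GFP} D. R. Grempel, S. Fishman and R. E. Prange, Localization in an incommensurate potential: an exactly solvable model, \emph{Phys. Rev. Lett.} 49 (1982).

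\bibitem{GS} L.-H. Gwa and H. Spohn, Six-vertex model, roughened surfaces, and an asymmetric spin Hamiltonian, \emph{Phys. Rev. Lett.} 68 (1992).

\bibitem{JM} M. Jara and G. R. Moreno Flores, Scaling of the Sasamoto-Spohn model in equilibrium, \emph{Electron. Commun. Probab.} 24 (2019).

\bibitem{LQSY} C. Landim, J. Quastel, M. Salmhofer and H.-T. Yau, Superdiffusivity of asymmetric exclusion process in dimensions one and two, \emph{Comm. Math. Phys.} 244 (2004).

\bibitem{LZP} M. Ljubotina, M. \v Znidari\v c and T. Prosen, Kardar-Parisi-Zhang physics in the quantum Heisenberg magnet, \emph{Phys. Rev. Lett.} 122 (2019).

\bibitem{Ll} P. Lloyd, Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian: non-existence of localized states, \emph{J. Phys. C} 2 (1969).

\bibitem{MSZ} J. B. Martin, A. Sly and L. Zhang, Convergence of the environment seen from geodesics in exponential last-passage percolation, arXiv:2106.05242.

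\bibitem{MCFM} G. Morettini, L. Capizzi, M. Fagotti and L. Mazza, Transport in a system with a tower of quantum many-body scars, arXiv:2502.10387.

\bibitem{NSY} B. Nachtergaele, R. Sims and A. Young, Quasi-locality bounds for quantum lattice systems I, \emph{J. Math. Phys.} 60 (2019).

\bibitem{PZK} V. Popkov, X. Zhang and A. Kl\"umper, Phantom Bethe excitations and spin helix eigenstates in integrable periodic and open spin chains, \emph{Phys. Rev. B} 104 (2021).

\bibitem{PS} M. Pr\"ahofer and H. Spohn, Exact scaling functions for one-dimensional stationary KPZ growth, \emph{J. Stat. Phys.} 115 (2004).

\bibitem{QS} J. Quastel and S. Sarkar, Convergence of exclusion processes and the KPZ equation to the KPZ fixed point, \emph{J. Amer. Math. Soc.} 36 (2023).

\bibitem{QV} J. Quastel and B. Valk\'o, $t^{1/3}$ superdiffusivity of finite-range asymmetric exclusion processes on $\mathbb Z$, \emph{Comm. Math. Phys.} 273 (2007).

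\bibitem{Ro} E. Rosenberg et al., Dynamics of magnetization at infinite temperature in a Heisenberg spin chain, \emph{Science} 384 (2024).

\bibitem{SS} T. Sasamoto and H. Spohn, Superdiffusivity of the 1D lattice Kardar-Parisi-Zhang equation, \emph{J. Stat. Phys.} 137 (2009).

\bibitem{SDKH} R. Sharipov, U. Duh, S. W. P. Kim and F. H\"ubner, Kardar-Parisi-Zhang superdiffusion in chaotic quantum circuits, arXiv:2610.07143.

\bibitem{SM} N. Shiraishi and T. Mori, Systematic construction of counterexamples to the eigenstate thermalization hypothesis, \emph{Phys. Rev. Lett.} 119 (2017).

\bibitem{Sp} H. Spohn, Nonlinear fluctuating hydrodynamics for anharmonic chains, \emph{J. Stat. Phys.} 154 (2014).

\end{thebibliography}

\end{document}
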